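\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Ot{\widetilde O}
\def\eps{\varepsilon}

\title{\bf Asymptotic enumeration of\\ $K_{s,t}$-free 0-1 matrices and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove for all $2\le s\le t$ that the binary logarithm of the number of $K_{s,t}$-free graphs on $n$ vertices is at most $(\frac12+o(1))(t-s+1)^{1/s}n^{2-1/s}$, and we prove the analogous bound for $0$-$1$ matrices. This is F\"uredi's upper bound on the number of edges of a single such graph. Hence Erd\H os's conjecture that there are $2^{(1+o(1))\ex(n,F)}$ $F$-free graphs, recently proved for $F=C_4$ by Yang, holds for $K_{3,3}$ and for every $K_{2,t}$. For these graphs $F$ we also show that a typical $F$-free graph has $(\frac12+o(1))\ex(n,F)$ edges, and that so does the largest $F$-free subgraph of $G(n,1/2)$. The last result answers a question of Babai, Simonovits and Spencer.
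\end{abstract}

\section{Introduction}\label{sec1}

Fix integers $2\le s\le t$. A $0$-$1$ matrix is \emph{$K_{s,t}$-free} if it has no all-$1$ submatrix of size $s\times t$ or $t\times s$; that is, if the bipartite graph it describes has no subgraph $K_{s,t}$. For example, the bold entries show that the first matrix below is not $K_{2,3}$-free. The second one is $K_{2,3}$-free, but not $K_{2,2}$-free.
\[
\begin{pmatrix}{\bf1}&0&{\bf1}&{\bf1}\\0&1&1&0\\{\bf1}&1&{\bf1}&{\bf1}\end{pmatrix},\qquad
\begin{pmatrix}1&1&1&0\\1&1&0&1\\0&0&1&1\end{pmatrix}.
\]
Every forbidden submatrix raises two questions: how many $1$'s can a matrix have, and how many matrices are there? If $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ are both forbidden, the second question has an exact answer. These are the $\Gamma$-free matrices, which B\'enyi and Hajnal \cite{BH} and B\'enyi and Nagy \cite{BN} counted bijectively by poly-Bernoulli numbers. If only the first is forbidden, there are $2^{\Theta(n\log^2n)}$ matrices of size $n\times n$ \cite{Sp}. If only an all-$1$ block is forbidden, the first question is Zarankiewicz's problem, and the second is the subject of this paper.

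Let $\ex(n,F)$ be the maximum number of edges of an $F$-free graph on $n$ vertices. Improving the constant of K\H ov\'ari, S\'os and Tur\'an \cite{KST}, F\"uredi \cite{F1} proved
\begin{equation}\label{furedi}
\ex(n,K_{s,t})\le\Big(\frac c2+o(1)\Big)n^{2-1/s},\qquad\text{where } c=(t-s+1)^{1/s}.
\end{equation}
Equality holds for $s=2$ \cite{F2} and for $s=t=3$ \cite{Br}. We call these the \emph{sharp cases}. To our knowledge they are the only cases in which $\ex(n,K_{s,t})$ is known asymptotically. In the sharp cases the adjacency matrices of extremal graphs are $K_{s,t}$-free matrices with $(c+o(1))n^{2-1/s}$ ones, which is again optimal \cite{F1}.

Taking subgraphs of an extremal graph gives $2^{\ex(n,F)}$ labelled $F$-free graphs. A conjecture attributed to Erd\H os says that there are only $2^{(1+o(1))\ex(n,F)}$ of them whenever $F$ contains a cycle. Erd\H os, Frankl and R\"odl \cite{EFR} proved it for non-bipartite $F$. The bound $2^{O(n^{2-1/s})}$ is due to Kleitman and Winston \cite{KW} for $C_4=K_{2,2}$, and to Balogh and Samotij \cite{BS2} for every $K_{s,t}$. Their constants are larger than the one in \eqref{furedi}. Morris and Saxton \cite{MS} disproved the conjecture for $C_6$, and left open whether it holds for complete bipartite graphs. Very recently Yang \cite{Y1} proved it for $C_4$; in \cite{Y2} he also found the asymptotics of the logarithm of the number of Sidon sets.

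Our main theorem says that for every $s$ and $t$, F\"uredi's bound holds without any loss for the logarithm of the number of graphs.

\begin{theorem}\label{thm1}
For all $2\le s\le t$, there are at most $2^{(c/2+o(1))n^{2-1/s}}$ $K_{s,t}$-free graphs on $\{1,\dots,n\}$, and at most $2^{(c+o(1))n^{2-1/s}}$ $K_{s,t}$-free $n\times n$ matrices.
\end{theorem}

Balogh, Bollob\'as and Simonovits \cite{BBS} conjectured that the number of edges of a typical $F$-free graph, divided by $\ex(n,F)$, is bounded away from $0$ and $1$. This is known for some complete bipartite graphs, including $C_4$ \cite{BS1,BS2}. In the sharp cases we find the limit.

\begin{theorem}\label{thm2}
Let $F=K_{3,3}$ or $F=K_{2,t}$ with $t\ge2$. There are $2^{(1+o(1))\ex(n,F)}$ $F$-free graphs on $\{1,\dots,n\}$, and almost all of them have $(\frac12+o(1))\ex(n,F)$ edges. The same holds for $n\times n$ matrices, with $\ex(n,F)$ replaced by the maximum number of $1$'s.
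\end{theorem}

The count of $C_4$-free graphs is Yang's theorem, and we claim no novelty for it. Outside the sharp cases we do not decide the conjecture; by Theorem~\ref{thm1} it holds whenever \eqref{furedi} is an equality. For rectangular matrices, $K_{3,3}$ and $K_{2,t}$ behave differently, see Corollary~\ref{rect}.

Babai, Simonovits and Spencer \cite{BSS} asked for the size of the largest $C_4$-free subgraph of the random graph $G(n,1/2)$. Balogh and Wagner \cite{BW} obtained the upper bound $0.472\,n^{3/2}$. Our last theorem shows that the answer is $(\frac14+o(1))n^{3/2}$.

\begin{theorem}\label{thm3}
Fix $p\in[\frac12,1]$. With probability tending to $1$, every $K_{s,t}$-free subgraph of $G(n,p)$ has at most $(pc/2+o(1))n^{2-1/s}$ edges. In the sharp cases the largest one has $(p+o(1))\ex(n,K_{s,t})$ edges.
\end{theorem}

The obstacle to all three theorems is the construction of Morris and Saxton \cite{MS}, which goes back to Saxton and Thomason \cite{ST2}. Double every vertex of a $K_{s,t}$-free graph, and replace every edge by any of the $7$ matchings of $K_{2,2}$. The result is $K_{s,t}$-free, and for $s=2$ it only just fails to refute the conjecture, because $7<2^{2^{3/2}}=7.10\dots$ In Section~\ref{sec2} we show that, up to negligible errors, all $K_{s,t}$-free graphs are matchings of a few auxiliary graphs, and that the degrees of these auxiliary graphs obey a weighted form of \eqref{furedi}. We count these matchings in Section~\ref{sec3}, and we prove Theorem~\ref{thm3} in Section~\ref{sec4}. The upper bounds use the hypergraph container theorem, but not the results of \cite{Y1,Y2}.

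\begin{convention}
We write $\log$ for $\log_2$, and $x_+=\max(x,0)$. Implied constants may depend on $s$ and $t$. The symbol $\Ot$ also hides a fixed power of $\log N$, where the number $N$ of vertices is assumed to be large.
\end{convention}

\section{The structure of $K_{s,t}$-free graphs}\label{sec2}

A \emph{clustered graph} is a graph $H$ with the following extra data. For every vertex $u$, the edges at $u$ are partitioned into nonempty sets, the \emph{clusters at $u$}. Every cluster $Q$ has an integer \emph{weight} $\kappa(Q)$ with $1\le\kappa(Q)\le|Q|$. If $\kappa(Q)=|Q|$, we call $Q$ \emph{plain}. Otherwise we call it \emph{large}, and we require
\begin{equation}\label{large}
\log(1+|Q|)\le\tfrac14\sqrt{\kappa(Q)}.
\end{equation}
A \emph{selection} is a set of edges of $H$ with at most one edge in each cluster.

\begin{notation}
We put $d=N^{1-1/s}$ and $m=Nd=N^{2-1/s}$.
\end{notation}

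\begin{theorem}\label{struct}
For every graph $G_0$ on $N$ vertices there is a collection of $2^{o(m)}$ clustered subgraphs $H$ of $G_0$ with the following properties.
\begin{enumerate}
\item[\rm(i)] Every $K_{s,t}$-free subgraph of $G_0$ becomes a selection of some $H$ after deleting $O(m/\log^2N)$ edges.
\item[\rm(ii)] If $V'$ and $W$ are vertex sets and $W$ contains all neighbours of $V'$ in $G_0$, then every $H$ satisfies
\[
\sum_{u\in V'}\ \sum_{Q\text{ at }u}\kappa(Q)^{1-1/s}\le c\,|V'|\,|W|^{1-1/s}+o(m).
\]
\end{enumerate}
The error terms are uniform in $G_0$, $H$, $V'$ and $W$.
\end{theorem}

The proof needs three lemmas. The first is the container theorem \cite{BMS,ST1}, in the formulation of Nenadov and Pham \cite{NP}.

\begin{lemma}\label{cont}
For all $\ell$ and $D$ there is $\eps_0>0$ with the following property. Let $|\Omega|=M$ and $0<\tau\le1$. Let $\mu$ be a probability measure on the $\ell$-subsets of $\Omega$ such that $\mu(\{F:F\supseteq\sigma\})\le D\tau^{|\sigma|-1}/M$ for all nonempty $\sigma\subseteq\Omega$. Then for every $X\subseteq\Omega$ containing no set in the support of $\mu$ there are $T\subseteq X$ and a set $C(T)$, depending only on $T$, such that $|T|\le\ell\tau M$, $|C(T)|\le(1-\eps_0)M$ and $X\subseteq T\cup C(T)$.
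\end{lemma}

Statements like the next one are known \cite{MS,FMS}. We give a short proof, using the vertex sampling idea of Ferber, McKinley and Samotij \cite{FMS}.

\begin{lemma}\label{rough}
Let $\eta=(s-1)^2/(st-1)$ and $\omega=(\log N)^{3/\eta}$. There are $2^{O(m/\log N)}$ subgraphs of $G_0$, each with at most $\omega m$ edges, such that every $K_{s,t}$-free subgraph of $G_0$ lies in one of them.
\end{lemma}
\begin{proof}
Choose $C_0\ge1$ with $\ex(x,K_{s,t})\le C_0x^{2-1/s}$ for all $x$. Let $G\subseteq G_0$ have $M=Km$ edges, where $K>\omega$. Put $q=(4C_0/K)^s$, so that $1/N\le q\le1$. Let $R$ contain each vertex independently with probability $q$, and let $\mathcal P$ be a maximal family of edge-disjoint copies of $K_{s,t}$ in $G[R]$. As $\E|R|^2\le2(qN)^2$, we have
\[
st\,\E|\mathcal P|\ge q^2M-2C_0(qN)^{2-1/s}=q^2M/2.
\]
For a copy $F$ let $\mu(F)=\P(F\in\mathcal P)/\E|\mathcal P|$. A nonempty edge set $\sigma$ covering $v$ vertices lies in at most one member of $\mathcal P$, and only if these vertices are in $R$. So the copies containing $\sigma$ have measure at most $2st\,q^{v-2}/M$.

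The ratio $(ij-1)/(i+j-2)$ is nondecreasing in $i,j\ge1$, where $i+j\ge3$. Hence if $\sigma$ lies in a copy, then $q^{v-2}\le\tau^{|\sigma|-1}$ for $\tau=q^{(s+t-2)/(st-1)}=O(K^{-1-\eta})$. Lemma~\ref{cont} now covers the $K_{s,t}$-free subgraphs of $G$ by $N^{O(\tau M)}=2^{O(m/\log^2N)}$ graphs with at most $(1-\eps_0/2)M$ edges each. Starting from $G_0$, we are done after $O(\log N)$ rounds.
\end{proof}

The third lemma replaces constraints of bounded size by a graph of small degree. Its proof adapts the pinning argument of Montanari \cite{Mo} and of Raghavendra and Tan \cite{RT}. Containers that retain further constraints are also the theme of \cite{Y2}.

\begin{lemma}\label{links}
For every $\ell\ge2$ there is $C$ with the following property. Let $0<\eps\le\frac12$, $M\ge1$, $|\Omega|\le M$, and let $\mathcal F$ be a family of subsets of $\Omega$. Then there are at most $\lceil M2^{\eps M+1}\rceil$ pairs $(H,\mathcal B)$, where $H\subseteq\Omega$ and $\mathcal B$ is a graph on $H$ of maximum degree at most $\eps^{-C}$, such that
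\begin{enumerate}
\item[\rm(a)] every $X\in\mathcal F$ satisfies $|X\setminus H|\le8\eps M$ for some pair;
\item[\rm(b)] every independent set of $\mathcal B$ of size at most $\ell$ lies in a member of $\mathcal F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal F$ be nonempty. It suffices to find one pair that satisfies (b), and satisfies (a) for at least $2^{-\eps M-1}|\mathcal F|$ members. Indeed, we can then repeat with the remaining members, and $|\mathcal F|\le2^M$.

For a nonempty $\mathcal G\subseteq\mathcal F$ let $p_e(\mathcal G)$ be the proportion of its members that contain $e$. Choose $\mathcal G$ to maximize
\[
\Psi(\mathcal G)=\log|\mathcal G|+\eps\sum_{e\in\Omega}p_e(\mathcal G)^2 .
\]
Then $|\mathcal G|\ge2^{-\eps M}|\mathcal F|$. Let $X$ be a uniformly random member of $\mathcal G$. Given $R\subseteq\Omega$, partition $\mathcal G$ according to $X\cap R$. The average of $\Psi$ over the parts, weighted by size, is at most $\Psi(\mathcal G)$, and the entropy of $X\cap R$ is at most $|R|$. Therefore
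\begin{equation}\label{pin}
\sum_{e\in\Omega}\Var\big(\P(e\in X\mid X\cap R)\big)\le|R|/\eps .
\end{equation}

Call $e$ \emph{heavy} if $\P(e\in X)\ge\eps$. A set $T\not\ni e$ with $1\le|T|<\ell$ \emph{repels} a heavy element $e$ if
\[
\P(T\subseteq X)\ge(\eps/2)^{\ell-1}\quad\text{and}\quad\P(e\in X\mid T\subseteq X)<\eps/2 .
\]
If such a $T$ lies in $R$, then the term of $e$ in \eqref{pin} is at least $\gamma=(\eps/2)^{\ell+1}$. Put $\rho=\eps^2\gamma$ and $q=\lceil\rho^{-\ell}\rceil$. Call a heavy element \emph{exceptional} if it is repelled by $q$ pairwise disjoint sets. Let $R$ contain each element independently with probability $\rho$. For an exceptional $e$, one of these $q$ sets lies in $R$ with probability more than $1/2$. Taking expectations in \eqref{pin}, we see that at most $2\rho M/(\eps\gamma)=2\eps M$ elements are exceptional.

For every other heavy $e$, let $B_e$ be the union of a maximal family of disjoint sets repelling $e$. Then $|B_e|\le\ell q$, and every set repelling $e$ meets $B_e$. At most $\eps M$ elements lie in more than $\ell q/\eps$ of the sets $B_e$. Let $H$ consist of the heavy elements that are neither exceptional nor of this last kind. Join $e,e'\in H$ in $\mathcal B$ if $e'\in B_e$ or $e\in B_{e'}$. The maximum degree is at most $2\ell q/\eps\le\eps^{-C}$.

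Since $\E|X\setminus H|\le4\eps M$, at least half of the members of $\mathcal G$ satisfy (a). Now let $e_1,\dots,e_j$ be independent in $\mathcal B$, with $j\le\ell$. The set $\{e_1,\dots,e_i\}$ misses $B_{e_{i+1}}$, so it does not repel $e_{i+1}$. By induction, $\P(e_1,\dots,e_i\in X)\ge(\eps/2)^i>0$ for all $i\le j$. This proves (b).
\end{proof}

\begin{proof}[\textbf{\textit{Proof of Theorem~\ref{struct}.}}]
\emph{The graphs $H$.} Take a graph from Lemma~\ref{rough}, and note that $\omega\ge\log^3N$. It has at most $2N/\omega$ vertices of degree above $\Delta=\omega^2d$; we delete all edges at these vertices. In a $K_{s,t}$-free graph, any $a$ vertices meet $O(ad+N)$ edges, by the counting argument of \cite{KST}. So a $K_{s,t}$-free subgraph loses $O(m/\log^2N)$ edges.

Apply Lemma~\ref{links} to the family of all $K_{s,t}$-free subgraphs of what is left, with $\ell=st$, $M=\omega m$ and $\eps=1/(\omega\log^2N)$. From each resulting graph $H$, repeatedly delete vertices of degree below $\delta=d/\log^2N$. This removes at most $m/\log^2N$ edges. We obtain $2^{o(m)}$ graphs $H$ with all degrees between $\delta$ and $\Delta$. Every $K_{s,t}$-free subgraph of $G_0$ has all but $O(m/\log^2N)$ of its edges in one of them.

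Fix one $H$. Two of its edges are \emph{linked} if they are adjacent in $\mathcal B$. Each edge is linked to at most $b$ others, where $1\le b=\Ot(1)$. A pair $(S,T)$ of disjoint vertex sets is \emph{clean} if all edges between $S$ and $T$ are in $H$ and no two of them are linked. By Lemma~\ref{links}(b), no pair with $|S|=s$ and $|T|=t$ is clean. It follows that
\begin{equation}\label{L}
\text{if $|S|=s$, then $(S,\{v\})$ is clean for at most $L=(t-1)(sb+1)$ vertices $v$.}
\end{equation}
Otherwise we could pick $t$ such vertices greedily, as the edges from one of them to $S$ are linked to the edges from at most $sb$ others.

\medskip
\emph{Twins.} Let $u\ne u'$. Each $v$ for which $(\{u,u'\},\{v\})$ is clean allows at least $(\delta/2)^{s-2}$ ways of adding, one by one, $s-2$ vertices to $\{u,u'\}$ so that the pair stays clean. By \eqref{L}, the number of such $v$ is at most
\begin{equation}\label{codeg}
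LN^{s-2}(\delta/2)^{2-s}=\Ot(N^{1-2/s}).
\end{equation}
Put $\lambda=2^{\sqrt{\log N}}$ and $\theta=d/\lambda$. Distinct vertices $u,u'$ are \emph{twins} if they have at least $\theta$ common neighbours in $H$. In that case, by \eqref{codeg}, the edges $vu$ and $vu'$ are linked for at least $\theta/2$ vertices $v$. For a fixed $u$ there are at most $\Delta b$ linked pairs of the form $vu,vu'$. So every vertex has at most $2\Delta b/\theta=\Ot(\lambda)$ twins.

\medskip
\emph{Clusters.} We identify the edges at a vertex $u$ with its neighbours, and form the clusters at $u$ one at a time. Take a neighbour not yet assigned. Let $B_j$ be the ball of radius $j$ around it in the twin graph induced on the unassigned neighbours. Let $j\ge0$ be the first index such that
\[
B_{j+1}=B_j\qquad\text{or}\qquad\log(1+|B_{j+1}|)\le\tfrac14\sqrt{|B_j|}.
\]
The new cluster is $Q=B_{j+1}$, its \emph{core} is $B_j$, and $\kappa(Q)=|B_j|$. Before this index the balls grow strictly, and once their size exceeds an absolute constant, it is at least squared in every step. Hence $j=O(\log\log N)$. We have obtained a clustered graph, in which vertices of different cores at $u$ are never twins.

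\medskip
\emph{Proof of} (i). Let $X\subseteq H$ be $K_{s,t}$-free. Repeatedly delete vertices of degree below $\delta$ in $X$, losing at most $m/\log^2N$ edges. The argument for \eqref{codeg}, with no links and with $t-1$ in place of $L$, shows that any two vertices now have $\Ot(N^{1-2/s})$ common neighbours in $X$.

If $uw$ and $uw'$ lie in the same cluster at $u$, then $w$ and $w'$ are at distance $O(\log\log N)$ in the twin graph. There are at most $N\lambda^{O(\log\log N)}=N^{1+o(1)}$ such pairs $w,w'$. So at most $N^{2-2/s+o(1)}$ pairs of edges of $X$ share a cluster. Deleting one edge from each pair leaves a selection.

\medskip
\emph{Proof of} (ii). We use a weighted version of F\"uredi's argument \cite{F1}, in which $s-2$ of the $t$ vertices are fixed in advance. Put $y(u,w)=|K|^{-1/s}$ if $w$ lies in a core $K$ at $u$, and $y(u,w)=0$ otherwise. Let
\[
g(u)=\sum_wy(u,w)=\sum_{Q\text{ at }u}\kappa(Q)^{1-1/s}\le\Delta .
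\]
With $\xi=1/\log N$, let $A$ be the set of $u\in V'$ such that $g(u)>c|W|^{1-1/s}+2\xi d$. It suffices to show that $|A|=\Ot(N\lambda^{-1/s})$, because then $|A|\Delta=o(m)$.

Below, $T$ ranges over the vertex sets of size $s-2$; for $s=2$ the only one is the empty set. Let $U_T$ be the set of $u\in A$ for which $(\{u\},T)$ is clean. We estimate in two ways the sum
\[
\Sigma=\sum_T\ \sum_{(u_1,\dots,u_s)}\ \sum_w\ \prod_{i=1}^sy(u_i,w).
\]
Here $u_1,\dots,u_s$ are distinct vertices of $U_T$, forming a set $S$, and $w$ ranges over the vertices outside $T$ for which $(S,T\cup\{w\})$ is clean.

Call $(u_1,\dots,u_s)$ \emph{bad} if it has distinct common neighbours $w,w'$ that are not twins, such that some edge $u_iw$ is linked to some edge $u_jw'$. There are $\Ot(m)$ choices for the linked edges. Every other vertex of the tuple is one of fewer than $\theta$ common neighbours of $w$ and $w'$. So there are $\Ot(m\theta^{s-1})=\Ot(N^s/\lambda)$ bad tuples. By \eqref{L}, each of them contributes at most $L^{s-1}$ to $\Sigma$.

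Now fix $T$ and a tuple that is not bad, and let $Z$ be the range of $w$. If $Z$ contained $t-s+2$ vertices no two of which are twins, then these and $T$ would form a set of $t$ vertices that makes a clean pair with $S$. This is impossible, so $Z$ meets at most $t-s+1=c^s$ cores at each $u_i$. By the inequality of arithmetic and geometric means,
\[
\sum_{w\in Z}\prod_{i=1}^sy(u_i,w)\le\frac1s\sum_{i=1}^s\sum_{w\in Z}y(u_i,w)^s\le c^s .
\]
Altogether,
\begin{equation}\label{upper}
\Sigma\le c^s\sum_T|U_T|^s+\Ot(N^s/\lambda).
\end{equation}

For the lower bound, fix $T$ and $w\notin T$. Let $Y_{T,w}$ be the sum of $y(u,w)$ over those $u\in U_T$ for which $(\{u\},T\cup\{w\})$ is clean, and put $Y_{T,w}=0$ for $w\in T$. Choose $u_1,\dots,u_s$ one by one among these vertices. Each choice excludes itself and at most $(s-1)b$ others, and $y\le1$. So $(T,w)$ contributes at least $(Y_{T,w}-s^2b)_+^s$ to $\Sigma$.

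For a given $u\in U_T$, at most $s(b+1)$ neighbours $w$ lie in $T$ or fail the cleanness condition. If $|U_T|\ge N^{3/(2s)}$, we therefore have
\[
\sum_{w\in W}(Y_{T,w}-s^2b)_+\ge\sum_{u\in U_T}\big(g(u)-s(b+1)\big)-s^2bN\ge(c+\xi)|W|^{1-1/s}|U_T| .
\]
By H\"older's inequality, such a $T$ contributes at least $(c+\xi)^s|U_T|^s\ge(c^s+\xi)|U_T|^s$ to $\Sigma$. For the remaining sets $T$, the sum of $|U_T|^s$ is at most $N^{s-1/2}$. Comparing with \eqref{upper} gives
\[
\sum_T|U_T|^s=\Ot(N^s/\lambda).
\]
On the other hand, every $u\in A$ has degree at least $\delta$, so it lies in $\Omega(\delta^{s-2})$ of the sets $U_T$. There are at most $N^{s-2}$ sets $T$, and $d^s=N^{s-1}$. One more use of H\"older's inequality yields
\[
\sum_T|U_T|^s=\Omega\left(\frac{(|A|\delta^{s-2})^s}{N^{(s-2)(s-1)}}\right)=\Omega\left(\frac{|A|^s}{(\log N)^{2s(s-2)}}\right).
\]
Thus $|A|^s=\Ot(N^s/\lambda)$, as required.
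\end{proof}

\section{The number of $K_{s,t}$-free matrices and graphs}\label{sec3}

To a clustered graph $H$ we assign a simple graph $H^*$. Its vertices are the clusters, and every edge of $H$ joins the two clusters containing it. The degree of $Q$ in $H^*$ is $|Q|$, and the selections of $H$ are exactly the matchings of $H^*$.

We therefore need a bound on the number $Z(G)$ of matchings of a graph, including the empty one, in terms of its degrees $d_v$. For regular graphs the sharp bound is due to Davies, Jenssen, Perkins and Roberts \cite{DJPR}. For irregular graphs we argue by induction at a vertex of maximum degree, as was done for independent sets in \cite{SSSZ}. Define
\[
f(0)=0,\qquad f(1)=\tfrac12,\qquad f(x)=0.499\sqrt x\quad(x\ge2).
\]

\begin{lemma}\label{match}
Every graph $G$ satisfies $\log Z(G)\le\Phi(G)$, where $\Phi(G)=\sum_vf(d_v)$.
\end{lemma}
\begin{proof}
Suppose first that all degrees are at most $2$, and put $\beta=2^{f(2)}=1.6309\dots$ We need $Z\le2\beta^{k-2}$ for a path with $k\ge2$ vertices, and $Z\le\beta^k$ for a cycle of length $k$. The initial values $2,3$ for paths and $4,7$ for cycles satisfy these bounds. Both sequences obey the Fibonacci recurrence, and $\beta^2>\beta+1$, so this case is done.

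For the other graphs we use induction on the number of edges. The differences $a_x=f(x)-f(x-1)$ decrease:
\[
a_1=0.5,\quad a_2=0.20569\dots,\quad a_3=0.15860\dots,\quad a_4=0.13370\dots,\quad\dots
\]
Choose an edge $uv$ for which $(x,y)=(d_u,d_v)$ is lexicographically largest. Then $x\ge3$, all degrees are at most $x$, and all neighbours of $u$ have degree at most $y$.

\emph{Case 1: $(x,y)\ne(3,2)$.} We use $Z(G)=Z(G-uv)+Z(G-u-v)$. Deleting the edge lowers $\Phi$ by $a_x+a_y$. Deleting both vertices lowers it by at least $f(x)+f(y)+(x-1)a_y+(y-1)a_x$. So the induction step follows if
\[
\varphi(x,y)=f(x)+f(y)+(x-2)a_y+(y-2)a_x+\log(2^{a_x+a_y}-1)
\]
is nonnegative. Put $h(x)=\varphi(x,x)$. Since $\log(2^z-1)$ is concave and $(x-y)(a_y-a_x)\ge0$, we have $\varphi(x,y)\ge\frac12(h(x)+h(y))$. Direct evaluation gives
\[
h(1)=0,\qquad h(2)>-0.19,\qquad h(3)>0.02,\qquad h(4)>0.23 .
\]
For $x\ge5$ we use $2a_x\ge0.499/\sqrt x$ and $2^z-1\ge z\ln2$ to get
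\[
h(x)\ge1.497\sqrt x-0.998/\sqrt x-\log\sqrt x-1.532>0.2;
\]
the middle expression is increasing, so it is enough to check $x=5$. Hence $h(x)+h(y)>0$ in this case.

\emph{Case 2: $(x,y)=(3,2)$.} No two vertices of degree $3$ are adjacent. Let $w$ be the other neighbour of $v$, and let $z=d_w$. We use
\[
Z(G)=Z(G-v)+Z(G-v-u)+Z(G-v-w).
\]
Deleting $v$ lowers $\Phi$ by $f(2)+a_3+a_z$. Deleting $u$ next lowers it by at least $f(2)+2a_2$. Deleting $w$ instead lowers it by at least $r_z$, where $r_1=0$, $r_2=f(1)+a_3$ and $r_3=f(2)+2a_2$. By induction,
\[
Z(G)\,2^{-\Phi(G)}\le2^{-f(2)-a_3-a_z}\big(1+2^{-f(2)-2a_2}+2^{-r_z}\big).
\]
For $z=1,2,3$ the right side is below $0.96$, $0.998$ and $0.95$, respectively.
\end{proof}

A selection can be chosen by first deciding on the large clusters, in at most $1+|Q|$ ways each, and then taking a matching among the plain clusters. By \eqref{large} and Lemma~\ref{match},
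\begin{equation}\label{count}
\log Z(H^*)\le\sum_Qf(\kappa(Q))\le\frac12\sum_Q\kappa(Q)^{1-1/s}-\frac{J(H)}{1000},
\end{equation}
where $J(H)$ is the sum of $\kappa(Q)^{1-1/s}$ over the clusters with $\kappa(Q)\ge2$.

\begin{proof}[\textbf{\textit{Proof of Theorem~\ref{thm1}.}}]
Apply Theorem~\ref{struct} to $G_0=K_n$ for graphs, and to $G_0=K_{n,n}$ for matrices. Put $E=\frac c2Nn^{1-1/s}$, which is the claimed exponent in both cases. We use (ii) with $V'=W$ equal to the whole vertex set in the first case, and with $V'$ equal to each side in turn in the second. This gives
\begin{equation}\label{budget}
\frac12\sum_Q\kappa(Q)^{1-1/s}\le E+o(m).
\end{equation}
By (i), a $K_{s,t}$-free graph is described by a choice of $H$, a selection of $H$, and $O(m/\log^2N)$ further edges. The first and the last can be chosen in $2^{o(m)}$ ways. By \eqref{count} and \eqref{budget}, there are at most $2^{E+o(m)}$ selections.
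\end{proof}

\begin{proof}[\textbf{\textit{Proof of Theorem~\ref{thm2}.}}]
In the sharp cases the extremal number is $E+o(m)$. So there are at least $2^{E-o(m)}$ graphs or matrices, and Theorem~\ref{thm1} gives the matching upper bound.

Fix $\zeta>0$. We show that only $2^{E-\Omega(m)}$ of them have a number of edges differing from $E/2$ by more than $3\zeta m$. Let $\zeta'\in(0,\zeta)$ be a small constant. By \eqref{count} and \eqref{budget}, the clustered graphs with $J(H)\ge\zeta'm$ account for at most $2^{E-\zeta'm/1000+o(m)}$ graphs.

Suppose that $J(H)<\zeta'm$. By \eqref{large}, the clusters of weight $1$ are exactly the singletons. Call an edge \emph{free} if both of its clusters are singletons. By \eqref{budget}, at most $E+o(m)$ edges are free. A selection has at most $J(H)$ other edges. They can be chosen in at most $2^{2J(H)}$ ways, because $\log(1+|Q|)\le2\sqrt{\kappa(Q)}$ for every cluster.

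For the graphs we are counting, the number of free edges in the selection must therefore differ from $E/2$ by more than $\zeta m$. By Hoeffding's inequality there are at most $2^{E-\zeta''m}$ such sets of free edges, where $\zeta''>0$ depends only on $\zeta$, $s$ and $t$. Taking $\zeta'<\zeta''/4$ completes the proof.
\end{proof}

The structure theorem also applies to rectangular matrices. In the two situations below, the maximum numbers of $1$'s are $(1+o(1))kn^{2/3}$ and $(1+o(1))k\sqrt{(t-1)n}$, by \cite{F1} and by taking rows of square extremal matrices. Since $\frac12\log5=1.16\dots$, the analogue of Erd\H os's conjecture is true in the first and false in the second.

\begin{corollary}\label{rect}
Let $k=\Theta(n)$.
\begin{enumerate}
\item[\rm(a)] If $k\le n$, there are $2^{(1+o(1))kn^{2/3}}$ $K_{3,3}$-free $k\times n$ matrices.
\item[\rm(b)] If $k\le n/4$, there are $5^{(1/2+o(1))k\sqrt{(t-1)n}}$ $K_{2,t}$-free $k\times n$ matrices.
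\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{struct} to $K_{k,n}$, with $V'$ the set of rows and $W$ the set of columns. The number of selections is at most $\prod(1+|Q|)$, taken over the clusters at rows. Every positive integer $x$ satisfies $\log(1+x)\le x^{2/3}$ and $\log(1+x)\le\frac12\sqrt x\,\log5$. (Check $x\le4$; after that, the ratio of the two sides decreases.) Together with \eqref{large} and (ii), this gives both upper bounds.

For the lower bound in (a), keep the $k$ rows with the most $1$'s of an extremal $n\times n$ matrix, and change any set of $1$'s to $0$'s. For (b), keep the $k$ rows with the most $1$'s of an extremal square matrix of order $\lfloor n/4\rfloor$. They contain at least $(\frac12-o(1))k\sqrt{(t-1)n}$ ones. As in \cite{ST2}, replace each $0$ by $0000$, and each $1$ by any of the five strings of length four with at most one $1$; then pad with zero columns. An all-$1$ block uses at most one column from each quadruple, so the new matrices are $K_{2,t}$-free.
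\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec4}

Let $\nu(G)$ be the size of a largest matching of $G$, and let $G_p$ be the random subgraph that keeps each edge independently with probability $p$. The following lemma takes the place of Lemma~\ref{match}.

\begin{lemma}\label{perc}
If $\frac12\le p\le1$, then $\E\,\nu(G_p)\le\frac p2\sum_v\sqrt{d_v}$ for every graph $G$.
\end{lemma}
\begin{proof}
Keeping each edge of $G_p$ with probability $1/(2p)$ gives $G_{1/2}$, so $\E\,\nu(G_p)\le2p\,\E\,\nu(G_{1/2})$. We may thus assume $p=\frac12$.

Let $L_v$ be the number of leaves of $G_{1/2}$ attached to $v$, and put $\gamma_v=\E(L_v-1)_+$. A matching covers at most one of these leaves, and it covers no isolated vertex. Hence $2\,\E\,\nu(G_{1/2})\le\sum_v(1-2^{-d_v}-\gamma_v)$. It suffices to prove that the charges $\psi(d_v)+\gamma_v$ have a nonnegative sum, where $\psi(y)=\frac12\sqrt y-1+2^{-y}$. We have
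\[
\psi(0)=\psi(1)=0,\qquad\psi(2)>-0.043,\qquad\psi(3)>-0.009,\qquad\psi(4)=0.0625 .
\]
Two neighbours $u,u'$ of $v$ both become leaves attached to $v$ with probability at least $2^{-d_u-d_{u'}}$. So $\gamma_v$ is at least the sum of these numbers over any family of disjoint pairs of neighbours. Also, $\gamma_v\ge\E L_v-1=\sum_{u\sim v}2^{-d_u}-1$.

We redistribute the charges according to the following table, and check that none ends up negative. There are no other payments.
\begin{center}
\begin{tabular}{|l||c|c|c|}
\hline
degree of the paying vertex&$3$&$4$&$\ge5$\\
\hline\hline
paid to each neighbour of degree $2$&$0.014$&$0.028$&$0.043$\\
\hline
paid to each neighbour of degree $3$&$0$&$0.012$&$0.012$\\
\hline
\end{tabular}
\end{center}

A vertex of degree $2$ needs $0.043$. It receives this if it has a neighbour of degree at least $5$. Otherwise let $y,y'\le4$ be the degrees of its neighbours. Then $2^{-y-y'}$ plus the amount received is at least $0.028+2^{-6}>0.043$, the minimum being attained at $\{y,y'\}=\{2,4\}$ and at $y=y'=3$.

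A vertex of degree $3$ with $j$ neighbours of degree $2$ needs $0.009+0.014j$. If two of its neighbours have degree at least $4$, then $j\le1$ and it receives at least $0.024$. Otherwise two neighbours have degree at most $3$. Then $\gamma_v$ is at least $2^{-6}$, $2^{-5}$ or $2^{-4}$ for $j=0$, $j=1$ or $j\ge2$, which is enough.

Finally let $d_v=y\ge4$. Pair up the neighbours that $v$ pays, leaving at most one over. The payment to a pair $u,u'$ exceeds $2^{-d_u-d_{u'}}$ by at most $0.009$ if $y=4$, and by at most $0.024$ if $y\ge5$. So the total payment exceeds $\gamma_v$ by at most $0.037\le\psi(4)$ if $y=4$, and by at most $0.012y+0.043\le\frac12\sqrt y-1\le\psi(y)$ if $5\le y\le15$. If $y\ge16$, then $\psi(y)\ge1$. Each paid neighbour $u$ gets less than $2^{-d_u}$, so the total payment is at most $\gamma_v+1$.
\end{proof}

\begin{proof}[\textbf{\textit{Proof of Theorem~\ref{thm3}.}}]
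Apply Theorem~\ref{struct} to $K_n$, and fix one of the clustered graphs $H$. The size of the largest selection of $H$ contained in $G(n,p)$ is distributed as $\nu(H^*_p)$. A large cluster contributes at most one edge to a matching, and $1\le\frac14\sqrt{\kappa(Q)}\le\frac p2\sqrt{\kappa(Q)}$ by \eqref{large}. Applying Lemma~\ref{perc} to the subgraph of $H^*$ induced by the plain clusters, and then \eqref{budget}, we get
\[
\E\,\nu(H^*_p)\le\frac p2\sum_Q\sqrt{\kappa(Q)}\le\frac{pc}2\,m+o(m).
\]
By \eqref{budget}, $H^*$ has $O(m)$ vertices, and changing the edges at one of them changes $\nu$ by at most $1$. Azuma's inequality for vertex exposure shows that, for a fixed $\zeta>0$, the probability that $\nu(H^*_p)$ exceeds its mean by $\zeta m$ is $2^{-\Omega(m)}$. There are only $2^{o(m)}$ graphs $H$, so with probability tending to $1$ this happens for none of them. The upper bound now follows from Theorem~\ref{struct}(i).

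For the lower bound, a fixed extremal graph has $(p+o(1))\ex(n,K_{s,t})$ of its edges in $G(n,p)$ with probability tending to $1$. In the sharp cases the two bounds agree.
\end{proof}

\end{document}
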